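\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\var}{\mathbf{var}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Almost-minimal surfaces and the Palais--Smale condition]{Almost-minimal surfaces and the \\ Palais--Smale condition for the area functional}
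\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension and codimension, surfaces with bounded area whose first variation tends to zero in the dual of Lipschitz vector fields subconverge to a stationary integral varifold. No bound on the mean curvature or on density ratios is assumed. This follows from a form of Allard's compactness theorem in which the bound on the first variation is replaced by an arbitrary modulus of continuity. As a consequence, min-max values of the area over isotopy-invariant classes are attained by stationary integral varifolds. The same holds for anisotropic energies close to the area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A soap film which is close to equilibrium is described by a surface $M$ on which the first variation of the area is small. Maggi, Scardicchio and Stuvard \cite{MSS} were led to such \emph{almost-minimal} surfaces by the action of gravity, and asked whether all their limits are accounted for by minimal surfaces with the same boundary $\Gamma$. The weakest of the measures of almost-minimality that they propose is the \emph{duality deficit}
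\begin{equation}\label{deficit}
\delta_{-\infty}(M):=\sup\Big\{\int_M\Div^MX\,d\Ha^m:\ X\in C^1_c(\R^n\setminus\Gamma;\R^n)\,,\ |\nabla X|\le1\Big\}\,.
\end{equation}
Their compactness theorem needs the much stronger information $\int_M|H_M|\to0$, because it starts from Allard's compactness theorem for integral varifolds \cite{Allard}. For deficits of duality type, their positive results concern Lipschitz graphs.

However, it is \eqref{deficit} that measures the slope of the area functional, and that minimization and min-max procedures directly drive to zero; see section \ref{section slope}. A surface with small duality deficit need not satisfy a monotonicity formula. A sequence of such surfaces could thus, in principle, converge to a diffuse object, or to a minimal surface with fractional multiplicity. We prove that this never happens. Here is a simplified version of our results, in which $\omega_m$ denotes the volume of the unit ball of $\R^m$.

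\begin{theorem*}
Let $1\le m\le n-1$, let $\Gamma\subset\R^n$ be a smooth compact oriented $(m-1)$-dimensional surface without boundary, and let $\{M_j\}_j$ be compact oriented $m$-dimensional surfaces with boundary $\Gamma$ such that
\[
\sup_j\Ha^m(M_j)<\infty\,,\qquad\lim_{j\to\infty}\delta_{-\infty}(M_j)=0\,.
\]
Up to extracting a subsequence, the following holds.

\medskip

\noindent{\bf Integrality:} The surfaces $M_j$ converge as varifolds, without loss of area, to a rectifiable varifold $V$ with integer multiplicity, which is stationary in $\R^n\setminus\Gamma$.

\medskip

\noindent{\bf Parity:} They also converge as currents to an integral current with boundary $\Gamma$, whose multiplicity has the same parity as that of $V$.

\medskip

\noindent{\bf Sharp density estimates:} For every $\e\in(0,1)$, the points $x\in M_j$ such that
\[
\Ha^m(M_j\cap B_r(x))<(1-\e)\,\omega_m r^m\qquad\mbox{for some $r<\dist(x,\Gamma)$}
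\]
form a set of area at most $C(n,\e)\,\delta_{-\infty}(M_j)$.

\medskip

\noindent Moreover, sequences of this kind are produced by any min-max procedure over a class of sweepouts which is invariant under isotopies. The corresponding min-max value is therefore the mass of a stationary integral varifold.
\end{theorem*}

\begin{remark}
The theorem is a consequence of a local result, Theorem \ref{thm main}. Allard's compactness theorem assumes $|\delta V_j(X)|\le C\sup|X|$. We only assume that $\delta V_j(X)\to0$, uniformly in $j$, when $\sup|X|\to0$ and $|\nabla X|\le1$. Every single rectifiable varifold has this continuity property (Proposition \ref{prop criterion}), so the hypothesis only asks that it be uniform along the sequence. If the bound on $\nabla X$ is replaced by a $C^{1,\alpha}$-bound, then the conclusion is false (Example \ref{example pillows}). The parity statement extends a theorem of White \cite{White}, which requires bounded first variations.
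\end{remark}

\begin{remark}
Almgren \cite{Alm65} and Pitts \cite{Pitts} obtain the integrality of min-max varifolds from an almost-minimizing property, established by combinatorial arguments and by cutting and pasting cycles. The theory for isotopies of Simon and Smith, see \cite{CDL}, concerns surfaces in three-manifolds. The theory with fixed boundary of De Lellis and Ramic \cite{DLR} concerns hypersurfaces, and the viscosity method of Rivi\`ere \cite{Riv} concerns two-dimensional surfaces. Theorem \ref{thm minmax} has no restriction on dimension, codimension or boundary, and follows from one step of steepest descent. Unlike those theories, it gives no regularity beyond that of a general stationary integral varifold.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm main} does not use the monotonicity formula, and applies to anisotropic energies which are $C^2$-close to the area. This yields the existence of stationary integral varifolds for such energies in every closed Riemannian manifold and in every codimension (Corollary \ref{cor existence}). The anisotropic min-max theories that we know of, such as \cite{DD,DHW}, are in codimension one.
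\end{remark}

\begin{remark}
The main new point is the lower density bound of section \ref{section convex}. It holds outside of a set whose measure is controlled linearly by the deficit. Lower density bounds are an assumption in the rectifiability theorem of De Philippis, De Rosa and Ghiraldin \cite{DDG}, and in the integrality theorem for minimizing sequences of De Rosa \cite{DeRosa}.

Several ingredients come from earlier work. Optimal transport maps were used as test fields by Castillon \cite{Castillon}, after projecting a submanifold on a plane, and by Serre \cite{Serre}. Such maps are not Lipschitz. We correct this with a convex envelope in the spirit of Lasry and Lions \cite{LL}, and obtain an analogue for convex functions of the constructions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. Once rectifiability is known, integrality follows from the strong constancy lemma of Allard \cite{Allard86}. We also recall, without having been able to check the precise statements, recent work of De Philippis, Gennaioli, Pigati and Rindler on quantitative forms of that lemma and on their use for varifolds with weakly controlled first variation. We claim no novelty for that step.
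\end{remark}

\begin{remark}
Two limitations should be stressed. First, $V$ can have higher multiplicity, even for two coaxial circles \cite[Example 3.5]{MSS}, so no-bubbling cannot be added to the conclusions. Second, we do not know whether Theorem \ref{thm main} holds for anisotropic energies far from the area.
\end{remark}

The paper is organized as follows. Section \ref{section slope} motivates the duality deficit, and section \ref{section varifolds} collects definitions and two preliminary lemmas. In section \ref{section convex} we construct our test fields and prove the basic density bound. The compactness theorem is proved in section \ref{section compactness}, and the sharp density estimates in section \ref{section sharp}. In section \ref{section minmax} we deal with boundaries, Palais--Smale sequences and min-max values.

\section{The slope of the area functional}\label{section slope}
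If $|\nabla X|\le1$ and $0\le s\le1/2$, then $x\mapsto x+sX(x)$ is a diffeomorphism, and the area formula gives
\begin{equation}\label{expansion}
\Ha^m\big((\Id+sX)(M)\big)=\Ha^m(M)+s\int_M\Div^MX\,d\Ha^m+O(s^2)\,\Ha^m(M)\,.
\end{equation}
The error term is uniform in $M$ and $X$. Hence, if $\delta_{-\infty}(M)\ge\e$, the area of $M$ can be decreased by an amount which depends only on $\e$ and on an upper bound for the area. For this reason we call \emph{Palais--Smale sequence} a sequence with bounded area and $\delta_{-\infty}(M_j)\to0$. A large mean curvature gives no such gain, as the next example shows.

\begin{example}\label{example spheres}
Let $D$ be the unit disk in $\R^m\times\{0\}\subset\R^{m+1}$, and let $\Gamma=\partial D$. If $M$ is the graph of $u\in C^\infty_c(D)$ with $|\nabla u|\le1$, then $\delta_{-\infty}(M)\le C\sup|\nabla u|$. Thus the graphs of $j^{-3/2}\chi(x)\sin(jx_1)$, where $\chi$ is a fixed cutoff, form a Palais--Smale sequence with $\int|H_{M_j}|\to\infty$. Another Palais--Smale sequence is obtained by adding to $D$ any finite collections of small spheres whose total area tends to zero. In this case $M_j$ may even become dense in $\R^{m+1}$.
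\end{example}

A slightly weaker notion of slope would not give compactness.

\begin{example}\label{example pillows}
Fix $t\in(0,1)$, and divide $\R^m$ into cubes of side $1/j$. Above each cube contained in $D$, at height $1/j$, place the boundary of a very flat box with rounded edges, whose projection covers the fraction $t/2$ of the cube. The union $M_j$ of $D$ and of these closed surfaces converges, as a varifold, to $D$ with multiplicity $1+t$. By the Arzel\`a--Ascoli theorem, $\int_{M_j}\Div^{M_j}X\to0$ uniformly on the fields $X$ which vanish on $\Gamma$ and are bounded in $C^{1,\alpha}$, for any fixed $\alpha>0$.
\end{example}

\section{Almost-minimal varifolds}\label{section varifolds}

\subsection{Varifolds and currents}
We refer to \cite{Simon,Federer} for background. We fix $1\le m\le n-1$ and an open set $U\subset\R^n$. We denote by $G$ the Grassmannian of $m$-planes in $\R^n$, by $P_S$ the orthogonal projection onto $S\in G$, and by $B_r(x)$ a \emph{closed} ball. Matrices carry the Hilbert--Schmidt norm, and $\nabla X$ is the Jacobian matrix of $X$. Unless otherwise stated, $C$ and $c$ depend only on $n$.

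A varifold $V$ is a Radon measure on $U\times G$, and its weight $\|V\|$ is its projection on $U$. It is \emph{rectifiable} if $V=\var(R,\theta)$ is induced by a countably $m$-rectifiable set $R$, with its tangent planes and with a multiplicity $\theta>0$. It is \emph{integral} if in addition $\theta$ takes integer values. We write $V_T$ for the integral varifold associated with an integer rectifiable current $T$.

\subsection{Energies close to the area}
Given a smooth function $F:U\times G\to(0,\infty)$, we set $\FF(V)=\int F\,dV$. The area corresponds to $F\equiv1$, and on a first reading one may take $F\equiv 1$ and $A=\Pi_S=P_S$ below. The first variation of $\FF$ is
\begin{equation}\label{first variation}
\delta_FV(X)=\int\Big\{\tr\big(A(x,S)\nabla X\big)+\partial_xF(x,S)\cdot X\Big\}\,dV\,,\qquad A=F\,P_S+D\,,
\end{equation}
where the matrix $D=P_S\,D\,(\Id-P_S)$ represents the differential of $F(x,\cdot)$ at $S$; see \cite{DDG}. Hence $\Pi_S:=A(x,S)/F(x,S)$ is a linear projection onto $S$, in general not orthogonal.

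We say that $F$ is {\bf close to the area} if $\|F(x,\cdot)-1\|_{C^2(G)}<\eta$ for every $x$, where $\eta=\eta(n)\in(0,1/2)$ is a constant which will be decreased finitely many times. This assumption is in force from now on. It implies
\begin{equation}\label{close}
|A(x,S)-P_S|\le C\eta\,.
\end{equation}
It also implies that $S\mapsto\Pi_S-P_S$ is $C\eta$-Lipschitz. Since $\tr\Pi_S^2=\tr\Pi_S=m$, for $S,\Lambda\in G$ and at a fixed $x$ we find
\begin{equation}\label{atomic}
\tr\big(A(x,S)(\Id-\Pi_\Lambda)\big)=\frac{F(x,S)}2\,\tr\big((\Pi_S-\Pi_\Lambda)^2\big)\ge\frac18\,|P_S-P_\Lambda|^2\,,
\end{equation}
provided $\eta$ is small. This is the ellipticity condition of De Rosa and Tione \cite{DT}.

\subsection{Measuring almost-minimality at a given scale}
For a varifold $V$ of finite mass in $U$ and for $\rho>0$, we define the {\bf deficit at scale $\rho$} by
\[
\dd(V,\rho):=\sup\Big\{\int\tr(A\,\nabla X)\,dV:\ X\in C^1_c(U;\R^n)\,,\ |X|\le\rho\,,\ |\nabla X|\le1\Big\}\,.
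\]
It is lower semicontinuous under varifold convergence. For the area, a bound
\[
|\delta V(X)|\le L\sup|X|+\e\sup|\nabla X|
\]
gives $\dd(V,\rho)\le L\rho+\e$. A bounded mean curvature, or a bounded force such as gravity, only contributes to $L$. The duality deficit only contributes to $\e$.

\begin{lemma}\label{lemma HB}
For every $\rho>0$ there is a Radon measure $\lambda$ on $U$ such that $\lambda(U)\le\dd(V,\rho)$ and
\begin{equation}\label{lambda}
\Big|\int\tr(A\,\nabla X)\,dV\Big|\le\int\Big(\frac{|X|}\rho+|\nabla X|\Big)\,d\lambda\qquad\forall X\in C^1_c(U;\R^n)\,.
\end{equation}
\end{lemma}

\begin{proof}
Embed $C^1_c(U;\R^n)$ into $C_0(U;\R^n)\times C_0(U;\R^{n\times n})$, endowed with the maximum of the two uniform norms, by $X\mapsto(X/\rho,\nabla X)$. On the image, the functional $\int\tr(A\nabla X)\,dV$ has norm $\dd(V,\rho)$. By the theorems of Hahn--Banach and Riesz, it is represented by a pair of measures $(g,E)$ with $|g|(U)+|E|(U)=\dd(V,\rho)$. We take $\lambda=|g|+|E|$.
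\end{proof}

\subsection{The constancy lemma}
We need the following form of the strong constancy lemma of \cite{Allard86}, and include the standard proof. Here $\Omega_r$ is the open ball of radius $r$ centered at $0\in\R^m$.

\begin{lemma}\label{lemma constancy}
Let $\{u_k\}_k$ be bounded in $L^1(\Omega_1)$ and converge, as distributions, to a constant $a$. Assume that, for some $\e_k\to0$,
\[
\Big|\int u_k\Div Z\Big|\le\e_k\sup\big(|Z|+|\nabla Z|\big)\qquad\forall Z\in C^\infty_c(\Omega_1;\R^m)\,.
\]
Then $u_k\to a$ in measure on $\Omega_{1/2}$.
\end{lemma}

\begin{proof}
As in Lemma \ref{lemma HB}, $\nabla u_k=g_k+\Div E_k$ for measures $g_k$ and $E_k$ whose total variations tend to zero. Mollifying at a scale so small that $u_k$ changes by at most $1/k$ in $L^1(\Omega_{3/4})$, we may assume that $u_k$, $g_k$ and $E_k$ are smooth in $\Omega_{3/4}$. Let $\chi\in C^\infty_c(\Omega_{3/4})$ be equal to $1$ on $\Omega_{1/2}$, and let $v_k=\chi\,(u_k-a)$. Then
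\[
\nabla v_k=\Div(\chi E_k)+h_k\,,\qquad h_k=(u_k-a)\nabla\chi+\chi g_k-E_k\nabla\chi\,.
\]
Convolving with $\mathcal K(z)=z/(m\omega_m|z|^m)$, the gradient of the fundamental solution of the Laplacian, we get
\[
v_k=\Delta^{-1}\Div\Div(\chi E_k)+\mathcal K*h_k\,.
\]
The first term tends to zero in measure, by the Calder\'on--Zygmund weak $L^1$-estimate. The functions $h_k$ are bounded in $L^1$, have supports in a fixed compact set, and converge weakly-$*$ to zero as measures. Approximating $\mathcal K$ in $L^1(\Omega_2)$ by continuous kernels, we see that $\mathcal K*h_k\to0$ in $L^1(\Omega_1)$.
\end{proof}

\section{Convex functions and lower density bounds}\label{section convex}
The deficit only controls test fields with bounded gradient. The next lemma provides such fields, which are uniformly small and yet expand a given set of small measure.

\begin{lemma}\label{lemma convex}
If $K\subset\R^m$ is compact and $\Le^m(K)<\omega_ms^m$, then there is $\varphi\in C^\infty(\R^m)$ such that
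\[
|\nabla\varphi|\le s\quad\mbox{and}\quad0\le\nabla^2\varphi\le\Id\quad\mbox{on $\R^m$}\,,\qquad\Delta\varphi\ge1\quad\mbox{on $K$}\,.
\]
\end{lemma}

\begin{proof}
{\it Step one}: We obtain all the properties except the upper bound on the Hessian. Let $O\supset K$ be a nonempty bounded open set with $\Le^m(O)=\omega_mt^m$ and $t\le s$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Villani}, there is a convex function $u$ whose gradient pushes Lebesgue measure on $O$ to Lebesgue measure on $\Omega_t$, and whose Alexandrov Hessian satisfies $\det\nabla^2u=1$ a.e.\ in $O$. Extending $u$ from $O$ as a supremum of affine functions with slopes in $\overline{\Omega_t}$, we may assume that it is convex and $s$-Lipschitz on $\R^m$.

By the arithmetic-geometric mean inequality, and since the singular part of $\Delta u$ is non-negative, $\Delta u\ge1$ in $O$ as distributions. After a mollification, $u$ is smooth, convex and $s$-Lipschitz, and $\Delta u\ge1$ on an open set $O'\supset K$.

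\medskip

\noindent{\it Step two}: We define
\[
v(x):=\sup\Big\{\sum_{i=0}^mt_i\Big(u(x+h_i)-\frac{|h_i|^2}2\Big):\ t_i\ge0\,,\ \sum_it_i=1\,,\ \sum_it_ih_i=0\Big\}\,.
\]
We have $u\le v\le u+s^2/2$. As a supremum of convex $s$-Lipschitz functions of $x$, the function $v$ is convex and $s$-Lipschitz. Let $g=|x|^2/2-u$ and $w=|x|^2/2-v$. Since $\sum_it_i|x+h_i|^2=|x|^2+\sum_it_i|h_i|^2$, we have
\[
w(x)=\inf\sum_it_i\,g(x+h_i)\,,
\]
with the same constraints. By Carath\'eodory's theorem, $w$ is the convex envelope of $g$. The infimum is attained, because $g$ is continuous and superlinear. Since both $v$ and $w$ are convex, $v\in C^{1,1}$ and $0\le\nabla^2v\le\Id$ a.e.

Let $x\in O'$ be a point where $v$ is twice differentiable. If $v(x)=u(x)$, then $v-u$ has a minimum at $x$, so that $\Delta v(x)\ge\Delta u(x)\ge1$. If $v(x)>u(x)$, then the infimum is attained at a combination in which $h_i\ne0$ for some $i$ with $t_i>0$. From
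\[
w(x)=\sum_it_i\,g(x+h_i)\ge\sum_it_i\,w(x+h_i)\ge w(x)
\]
we deduce that $w$ is affine on a segment having $x$ in its interior. The second derivative of $v$ along that segment equals $1$. As $\nabla^2v(x)\ge0$, we again get $\Delta v(x)\ge1$. Thus $\Delta v\ge1$ a.e.\ in $O'$, and a mollification of $v$ has the required properties.
\end{proof}

An orthonormal basis of $\R^n$ determines $\kappa=\binom nm$ coordinate projections $p_I:\R^n\to\R^m$. We now show that, if a definite fraction of the mass in a ball has small coordinate projections, then that mass is paid for by the deficit.

\begin{lemma}\label{lemma covering}
There is $\sigma=\sigma(n)\in(0,1)$ with the following property. Let $V$ be a varifold of finite mass in $U$, let $\mu=\|V\|$, $\rho>0$ and $E\subset U$. Assume that for every $x\in E$ there are a radius $0<r\le\rho$ with $B_r(x)\subset U$, a compact set $K\subset B_{r/2}(x)$, and an orthonormal basis, such that
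\begin{equation}\label{covering hp}
\mu(K)\ge2^{-m-2}\mu(B_r(x))\,,\qquad\Le^m(p_I(K))<\omega_m(\sigma r)^m\quad\forall I\,.
\end{equation}
Then $\mu(E)\le C\,\dd(V,\rho)$.
\end{lemma}

\begin{proof}
Fix $x\in E$. Let $\varphi_I$ be given by Lemma \ref{lemma convex} for the set $p_I(K)$ and for $s=\sigma r$. The function $\Phi=\sum_I\varphi_I\circ p_I$ is convex, with $|\nabla\Phi|\le\kappa\sigma r$ and $|\nabla^2\Phi|\le C$.

Given $S\in G$, by the Cauchy--Binet formula there is $I$ such that the Jacobian of $p_I|_S$ is at least $\kappa^{-1/2}$. The singular values of $p_I|_S$ are at most $1$, so each of them is at least $\kappa^{-1/2}$. In other words, $p_IP_S\,p_I^*\ge\kappa^{-1}\Id$. Therefore, on $K$ and for every $S\in G$,
\[
\tr(P_S\nabla^2\Phi)\ge\tr\big(p_IP_S\,p_I^*\,(\nabla^2\varphi_I)\circ p_I\big)\ge\kappa^{-1}\,.
\]
Moreover, $\tr(P_S\nabla^2\Phi)\ge0$ everywhere.

Let $X=\zeta\,\nabla\Phi$, where $0\le\zeta\le1$ is a smooth cutoff supported in $B_r(x)$, with $\zeta=1$ on $B_{r/2}(x)$ and $|\nabla\zeta|\le4/r$. Then $|X|\le C\rho$ and $|\nabla X|\le C$. By \eqref{close} and \eqref{lambda},
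\[
\kappa^{-1}\mu(K)-C(\eta+\sigma)\,\mu(B_r(x))\le\int\tr(A\,\nabla X)\,dV\le C\,\lambda(B_r(x))\,.
\]
If $\eta$ and $\sigma$ are small, \eqref{covering hp} gives $\mu(B_r(x))\le C\lambda(B_r(x))$. By Besicovitch's covering theorem, $\mu(E)\le C\lambda(U)\le C\,\dd(V,\rho)$.
\end{proof}

Given a varifold $V$ and $a>0$, we consider the set of points of low density
\[
E(V,\rho,a):=\Big\{x:\ \|V\|(B_r(x))<a\,\omega_mr^m\ \mbox{ for some $0<r\le\rho$ with $B_r(x)\subset U$}\Big\}\,.
\]
This set is open, since balls are closed.

\begin{proposition}\label{prop density}
Let $a_0=\sigma^m$. If $V$ is an integral varifold of finite mass in $U$, then
\[
\|V\|\big(E(V,\rho,a_0)\big)\le C\,\dd(V,\rho)\qquad\forall\rho>0\,.
\]
\end{proposition}

\begin{proof}
Let $V=\var(R,\theta)$ and $\mu=\|V\|$. At $\mu$-a.e.\ $x\in E(V,\rho,a_0)$, the density of $\mu$ is $\theta(x)\ge1>a_0$. By repeatedly halving the radius in the definition of $E(V,\rho,a_0)$, we find $r\le\rho$ with $B_r(x)\subset U$ and
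\[
\mu(B_r(x))<a_0\,\omega_mr^m\,,\qquad\mu(B_{r/2}(x))\ge a_0\,\omega_m(r/2)^m\,.
\]
Choose a compact set $K\subset R\cap B_{r/2}(x)$ with $\mu(K)\ge\mu(B_{r/2}(x))/2$. Then $\mu(K)\ge2^{-m-1}\mu(B_r(x))$. Since $\theta\ge1$, we also have
\[
\Le^m(p_I(K))\le\Ha^m(K)\le\mu(K)<\omega_m(\sigma r)^m\,.
\]
We conclude by Lemma \ref{lemma covering}.
\end{proof}

\begin{remark}
If $U=\R^n$, the mass $\mathbf M$ of $V$ is positive, and $a_0\omega_m\rho^m=2\mathbf M$, then every point has low density. We thus obtain $\mathbf M\le C\,\dd(V,C\,\mathbf M^{1/m})$. This is a form of the isoperimetric inequality which only involves Lipschitz test fields. For bounded first variations and energies close to the area, the isoperimetric inequality is due to De Philippis and Pigati \cite{DP} for surfaces in $\R^3$ and, as we recall, to Firester, Tsiamis and De Rosa in higher dimensions.
\end{remark}

\section{The compactness theorem}\label{section compactness}

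\begin{theorem}[Compactness without bounds on the first variation]\label{thm main}
Let $F$ be close to the area, and let $\{V_j\}_j$ be integral $m$-varifolds in an open set $U\subset\R^n$ such that
\begin{equation}\label{main hp}
\sup_j\|V_j\|(U)<\infty\,,\qquad\lim_{\rho\to0^+}\limsup_{j\to\infty}\dd(V_j,\rho)=0\,.
\end{equation}
Then, up to extracting a subsequence, $V_j\to V$ for an integral varifold $V$.

If in addition $V_j=V_{T_j}$ for integer rectifiable currents $T_j$ with $\partial T_j=0$ in $U$, then, up to a further subsequence, $T_j\to T$ for an integer rectifiable current $T$, and
\[
V=V_T+2\,W\qquad\mbox{for an integral varifold $W$}\,.
\]
\end{theorem}

\begin{proof}
By the compactness of Radon measures we may assume that $V_j\to V$. In the second case, by the Federer--Fleming theorem, we may also assume that $T_j\to T$, with $T$ integer rectifiable and $\|T\|\le\|V\|$. We set $\mu_j=\|V_j\|$, $\mu=\|V\|$, and $d(\rho)=\limsup_j\dd(V_j,\rho)$. Then $\dd(V,\rho)\le d(\rho)\to0$ as $\rho\to0^+$.

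\medskip

\noindent{\it Step one}: We prove that $\mu$ has positive lower $m$-dimensional density at $\mu$-a.e.\ point. If $x\in E(V,\rho,a_0)$, there are $r\le\rho$ and $\e>0$ such that $B_{r+\e}(x)\subset U$ and $\mu(B_{r+\e}(x))<a_0\omega_mr^m$. The same inequality holds for $\mu_j$ if $j$ is large, and then $B_\e(x)\subset E(V_j,\rho,a_0)$. Hence every compact set $K\subset E(V,\rho,a_0)$ has an open neighborhood $O$ which is contained in $E(V_j,\rho,a_0)$ for all large $j$. By Proposition \ref{prop density},
\[
\mu(K)\le\liminf_{j\to\infty}\mu_j(O)\le C\,d(\rho)\,.
\]
Thus $\mu(E(V,\rho,a_0))\le C\,d(\rho)$. A point where the lower density vanishes belongs to $E(V,\rho,a_0)$ for every $\rho$, and the claim follows.

\medskip

\noindent{\it Step two}: We prove that $\mu=\theta\,\Ha^m\llcorner R$ for a countably $m$-rectifiable set $R$. By step one, $\mu$ is concentrated on the Borel set $Y$ where its upper density is positive. This set has $\sigma$-finite $\Ha^m$-measure \cite[Theorem 3.2]{Simon}. It is therefore the union of a countably $m$-rectifiable set $R$ and of countably many purely unrectifiable Borel sets of finite $\Ha^m$-measure.

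We show that $\mu(P)=0$ for every purely unrectifiable Borel set $P\subset Y$ with $\Ha^m(P)<\infty$. This includes the case $\Ha^m(P)=0$, so the claim will follow from the Radon--Nikodym theorem.

By the Besicovitch--Federer theorem \cite[3.3.13]{Federer}, the projection of $P$ on almost every $m$-plane is negligible. Hence there is an orthonormal basis such that $\Le^m(p_I(P))=0$ for every $I$. At every $x\in Y$ there are arbitrarily small radii $r$ with
\[
\mu(B_r(x))\le2^{m+1}\mu(B_{r/2}(x))\,,
\]
for otherwise $\mu(B_r(x))=O(r^{m+1})$ as $r\to0^+$. At $\mu$-a.e.\ $x\in P$ we also have $\mu(P\cap B_r(x))/\mu(B_r(x))\to1$. For such $x$, and for any $\rho>0$, we can thus find $r\le\rho$ and a compact set $K\subset P\cap B_{r/2}(x)$ satisfying \eqref{covering hp}. Lemma \ref{lemma covering} gives $\mu(P)\le C\,\dd(V,\rho)$, and we let $\rho\to0^+$.

\medskip

\noindent{\it Step three}: We blow up the sequence at a typical point, and prove that $V=\var(R,\theta)$. Choose $\rho_k\to0$ with $d(\rho_k)\le2^{-k}$, and let $\lambda^k_j$ be given by Lemma \ref{lemma HB} for $V_j$ and $\rho_k$. Along a diagonal subsequence, $\lambda^k_j$ converges weakly-$*$ as $j\to\infty$ to a measure $\lambda^k$, with $\lambda^k(U)\le2^{-k}$. The derivatives
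\[
D_k(x)=\lim_{r\to0^+}\frac{\lambda^k(B_r(x))}{\mu(B_r(x))}
\]
exist $\mu$-a.e.\ and satisfy $\int\sum_kD_k\,d\mu<\infty$.

Disintegrate $V=\mu\otimes V_x$, where the $V_x$ are probability measures on $G$. At $\mu$-a.e.\ $x$ the following properties hold:
\begin{enumerate}
\item[(a)] $D_k(x)\to0$ as $k\to\infty$;
\item[(b)] $R$ has an approximate tangent plane $\Lambda$ at $x$, and the blow-ups of $V$ at $x$ converge to $\theta(x)\,(\Ha^m\llcorner\Lambda)\otimes V_x$, with $0<\theta(x)<\infty$;
\item[(c)] in the case of currents, the blow-ups of $T$ at $x$ converge to $a(x)\llbracket\Lambda\rrbracket$, where $a(x)$ is an integer and $|a(x)|\le\theta(x)$ is the multiplicity of $T$ at $x$.
\end{enumerate}
We fix such a point, and write $\theta=\theta(x)$, $a=a(x)$ and $A_S=A(x,S)$.

Choose $r_k\le\rho_k$ so small that $\lambda^k(B_{2r_k}(x))\le(D_k(x)+1/k)\,\mu(B_{2r_k}(x))$. Then choose $j_k$ so large that
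\[
r_k^{-m}\,\lambda^k_{j_k}(B_{2r_k}(x))\to0\,,
\]
and that the images $W_k=\var(R_k,\theta_k)$ of $V_{j_k}$ under $y\mapsto(y-x)/r_k$ converge to the limit in (b). In the case of currents, we also require that the images $T'_k$ of $T_{j_k}$ converge to $a\llbracket\Lambda\rrbracket$.

We test \eqref{lambda} with $X(y)=r_k\,\xi((y-x)/r_k)$, and use $r_k\le\rho_k$ and the continuity of $A$. This gives a sequence $\e_k\to0$ such that
\begin{equation}\label{blowup}
\Big|\int\tr(A_S\nabla\xi)\,dW_k\Big|\le\e_k\sup\big(|\xi|+|\nabla\xi|\big)
\end{equation}
for every $C^1$ field $\xi$ supported in $B_2(0)$.

Take $\xi(y)=\zeta(y)(\Id-\Pi_\Lambda)y$, where $\zeta\ge0$ is a cutoff with $\zeta(0)>0$. On $\Lambda$ we have $\nabla\xi=\zeta\,(\Id-\Pi_\Lambda)$. Letting $k\to\infty$ in \eqref{blowup}, we get
\[
\int_G\tr\big(A_S(\Id-\Pi_\Lambda)\big)\,dV_x(S)=0\,.
\]
By \eqref{atomic}, $V_x$ is the Dirac mass at $\Lambda$. Hence $V=\var(R,\theta)$, and $W_k\to\theta\,\var(\Lambda,1)$.

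\medskip

\noindent{\it Step four}: We prove that $\theta$ is an integer. We identify $\Lambda$ with $\R^m$, write $y=(y',y'')\in\Lambda\times\Lambda^\perp$, and set $p(y)=y'$. Let $\zeta=\zeta(y'')\in[0,1]$ be a smooth cutoff, supported in $\{|y''|<1\}$ and equal to $1$ on $\{|y''|\le1/2\}$. We define
\[
N_k(z):=\sum_{y\in R_k\cap p^{-1}(z)}\zeta(y'')\,\theta_k(y)\,,\qquad z\in\Omega_1\,.
\]
If $J_S$ denotes the Jacobian of $p|_S$, the area formula gives
\begin{equation}\label{area formula}
\int N_k\,f\,dz=\int\zeta(y'')\,f(y')\,J_S\,dW_k\qquad\forall f\in C_c(\Omega_1)\,.
\end{equation}
Thus $N_k$ is bounded in $L^1(\Omega_1)$ and converges to $\theta$ as distributions. The compact set $Q=\{|y'|\le1,\ 1/2\le|y''|\le1\}$ does not meet $\Lambda$, so that
\begin{equation}\label{exceptional}
\Le^m\big(p(R_k\cap Q)\big)\le\|W_k\|(Q)\to0\,.
\end{equation}
Outside of $p(R_k\cap Q)$, the function $N_k$ takes integer values a.e.

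Given $Z\in C^\infty_c(\Omega_1;\Lambda)$, we use \eqref{blowup} with $\xi(y)=\zeta(y'')Z(y')$. The term containing $\nabla\zeta$ is at most $C\|W_k\|(Q)\sup|Z|$. Since $\Pi_\Lambda$ is the identity on $\Lambda$, we have $\tr(A_\Lambda\nabla(Z\circ p))=F(x,\Lambda)\,(\Div Z)\circ p$. Moreover, as $W_k\to\theta\,\var(\Lambda,1)$,
\[
\int_{B_2(0)\times G}\big(|A_S-A_\Lambda|+|1-J_S|\big)\,dW_k\to0\,.
\]
Combining these facts with \eqref{area formula}, we find $\e_k'\to0$, independent of $Z$, such that
\[
\Big|\int N_k\Div Z\Big|\le\e'_k\sup\big(|Z|+|\nabla Z|\big)\,.
\]
By Lemma \ref{lemma constancy}, $N_k\to\theta$ in measure on $\Omega_{1/2}$. In view of \eqref{exceptional}, $\theta$ is an integer.

\medskip

\noindent{\it Step five}: We prove the statement on currents. Let $\tau_k(y)=\pm1$ according to whether $p$ preserves or reverses the orientation of $T'_k$ at $y$, and set
\[
n_k(z):=\sum_{y\in R_k\cap p^{-1}(z)}\tau_k(y)\,\zeta(y'')\,\theta_k(y)\,.
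\]
Then $\int n_kf\,dz=T'_k(\zeta\,f(y')\,dy')$, so $n_k$ converges to $a$ as distributions, and $|n_k|\le N_k$. Given $Z$ as above, let $\alpha$ be the pull-back under $p$ of the contraction of $dz$ with $Z$, so that $d\alpha=\Div Z(y')\,dy'$. Since $T'_k(d(\zeta\alpha))=0$,
\[
\Big|\int n_k\Div Z\Big|=\big|T'_k(d\zeta\wedge\alpha)\big|\le C\,\|W_k\|(Q)\,\sup|Z|\,.
\]
By Lemma \ref{lemma constancy}, $n_k\to a$ in measure on $\Omega_{1/2}$. Now $N_k-n_k$ is an even integer a.e.\ outside of $p(R_k\cap Q)$. Hence $\theta-a$ is even. As $|a|\le\theta$, we conclude that $W=\var(R,(\theta-|a|)/2)$ is an integral varifold, and $V=V_T+2W$.
\end{proof}

The proof also characterizes rectifiability, and shows that \eqref{main hp} holds for every constant sequence of integral varifolds of finite mass. Related criteria follow from the work of De Philippis and Rindler \cite{DR}.

\begin{proposition}\label{prop criterion}
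Let $V$ be a varifold of finite mass in $U$, whose weight has positive upper $m$-dimensional density $\|V\|$-a.e. Then $V$ is rectifiable if and only if $\dd(V,\rho)\to0$ as $\rho\to0^+$.
\end{proposition}

\begin{proof}
If $\dd(V,\rho)\to0$, we apply steps two and three above to the constant sequence $V_j=V$. These steps only use the positivity of the upper density, and not the integrality of $V_j$.

Conversely, let $V$ be rectifiable, and let $X_k\to0$ uniformly, with $|\nabla X_k|\le1$. Since $A=P_SA$, the quantity $\tr(A\nabla X_k)$ only depends on the tangential gradient $\nabla X_k\,P_S$. On any $C^1$ submanifold, the tangential gradients of the $X_k$ converge to zero weakly-$*$ in $L^\infty$. The weight of $V$ is concentrated on countably many such submanifolds, and has finite mass. Hence $\int\tr(A\nabla X_k)\,dV\to0$.
\end{proof}

\section{Sharp density estimates}\label{section sharp}
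For the area functional, the compactness theorem allows us to replace the constant $a_0$ of Proposition \ref{prop density} with any constant smaller than $1$.

\begin{theorem}[Density estimate]\label{thm sharp}
Let $F\equiv1$ and $\e\in(0,1)$. If $V$ is an integral varifold of finite mass in $U$, then
\[
\|V\|\big(E(V,\rho,1-\e)\big)\le C(n,\e)\,\dd(V,\rho)\qquad\forall\rho>0\,.
\]
\end{theorem}

\begin{proof}
Let $\mu=\|V\|$, and let $\lambda$ be as in Lemma \ref{lemma HB}. Since the density of $\mu$ is a.e.\ at least $1$, for $\mu$-a.e.\ $x\in E(V,\rho,1-\e)$ there is $r\le\rho$ with $B_r(x)\subset U$ and
\begin{equation}\label{stopping}
\mu(B_r(x))<(1-\e)\,\omega_mr^m\,,\qquad\mu(B_{2^{-i}r}(x))\ge(1-\e)\,\omega_m(2^{-i}r)^m\quad\forall i\ge1\,.
\end{equation}
By Besicovitch's covering theorem, it suffices to show that \eqref{stopping} implies $\mu(B_r(x))\le C(n,\e)\,\lambda(B_r(x))$.

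If this fails, by rescaling we find integral varifolds $W_k$ in the open unit ball, which satisfy \eqref{stopping} with $x=0$ and $r=1$, and such that
\[
|\delta W_k(X)|\le\frac{\omega_m}k\,\sup\big(|X|+|\nabla X|\big)
\]
for every compactly supported $X$. By Theorem \ref{thm main}, a subsequence converges to a stationary integral varifold $W$. By \eqref{stopping}, the origin belongs to the support of $W$, and the mass of $W$ is at most $(1-\e)\omega_m$. This contradicts the monotonicity formula for $W$.
\end{proof}

If $U=\R^n\setminus\Gamma$ and $V$ is induced by a surface $M$, then $\dd(V,\rho)\le\delta_{-\infty}(M)$ for every $\rho$. Letting $\rho\to\infty$, we obtain the density estimate stated in the introduction. The linear dependence on the deficit is optimal. Indeed, if $M$ is the union of a flat disk and of a small sphere lying away from it, then the whole sphere consists of points of low density, while $\delta_{-\infty}(M)$ is at most a constant times the area of the sphere.

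\section{Palais--Smale sequences and min-max values}\label{section minmax}
In this section we work in either one of the following settings.
\begin{enumerate}
\item[(E)] $N=\R^n$, $F\equiv1$, and $\|X\|:=\sup|\nabla X|$.
\item[(R)] $N$ is a closed Riemannian $n$-manifold, and $\|X\|:=\sup(|X|+|\nabla X|)$. The integrand $F$ is a smooth function on the bundle of tangent $m$-planes, with $\|F(x,\cdot)-1\|_{C^2}<\eta$ for every $x\in N$.
\end{enumerate}
In both cases $\Gamma\subset N$ is a smooth compact $(m-1)$-dimensional submanifold without boundary, possibly empty. Constants may now depend on $N$, $F$ and $\Gamma$. For a compactly supported varifold $V$ in $N$ we set
\[
\delta_{-\infty}(V):=\sup\big\{\delta_FV(X):\ X\in C^1_c(N\setminus\Gamma;TN)\,,\ \|X\|\le1\big\}\,,
\]
which agrees with \eqref{deficit} in case (E).

\subsection{The Palais--Smale condition}

\begin{theorem}[Palais--Smale condition]\label{thm PS}
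Let $\{V_j\}_j$ be compactly supported integral $m$-varifolds in $N$ with
\[
\sup_j\FF(V_j)<\infty\,,\qquad\lim_{j\to\infty}\delta_{-\infty}(V_j)=0\,.
\]
Then, up to extracting a subsequence, $V_j\to V$ and $\FF(V_j)\to\FF(V)$, where $V$ is a compactly supported integral varifold in $N$ which is $F$-stationary in $N\setminus\Gamma$.

If $\Gamma$ is oriented and $V_j=V_{T_j}$ for integral currents with $\partial T_j=\llbracket\Gamma\rrbracket$, then we may also assume that $T_j\to T$, with $\partial T=\llbracket\Gamma\rrbracket$ and $V=V_T+2W$ for an integral varifold $W$.
\end{theorem}

\begin{proof}
We may assume that $V_j\to V$ and, in the case of currents, that $T_j\to T$. Clearly $V$ is $F$-stationary in $N\setminus\Gamma$, and $\partial T=\llbracket\Gamma\rrbracket$. Set $\mu_j=\|V_j\|$ and $\mu=\|V\|$.

\medskip

\noindent{\it Step one}: No mass escapes to infinity in case (E). Let $\Gamma$ be contained in the interior of $B_L(0)$. Let $\psi$ be a smooth function with $\psi=0$ on $[0,L]$, $0\le\psi''\le1$, and $\psi''=1$ on $[2L,\infty)$. The function $\Psi(x)=\psi(|x|)$ is convex, has bounded Hessian, and satisfies $\nabla^2\Psi\ge\Id/3$ for $|x|\ge3L$. We test with $\nabla\Psi$, multiplied by a cutoff at a scale so large that it equals $1$ near the support of $V_j$. This field has norm at most $C$, and thus
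\[
\mu_j(\{|x|\ge3L\})\le C\,\delta_{-\infty}(V_j)\to0\,.
\]
In both settings, therefore, $V$ has compact support and $\FF(V_j)\to\FF(V)$.

\medskip

\noindent{\it Step two}: We prove that $\mu(\Gamma)=0$. Let $d=\dist(\cdot,\Gamma)$. The field $Y=\nabla(d^2/2)$ is smooth near $\Gamma$, and $|Y|=d$. Up to an error $O(d)$, $\nabla Y$ is the orthogonal projection $P$ onto a space of dimension $n-m+1$. For dimensional reasons, $\tr(P_SP)\ge1$ for every $m$-plane $S$. By \eqref{close}, the integrand of the first variation along $Y$ is at least $1/2$ in a neighborhood of $\Gamma$.

Let $\chi$ be a cutoff with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For small $0<2s<r$, the field $X=(\chi(d/r)-\chi(d/s))\,Y$ vanishes near $\Gamma$ and satisfies $\|X\|\le C$. Hence
\[
\mu_j(\{2s<d<r\})\le C\,\delta_{-\infty}(V_j)+C\,\mu_j(\{s\le d\le2s\})+C\,\mu_j(\{r\le d\le2r\})\,.
\]
We have $\mu_j(\Gamma)=0$, because $V_j$ is rectifiable. Letting first $s\to0^+$, and then $j\to\infty$, we find
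\[
\mu(\Gamma)\le\mu(\{d<r\})\le C\,\mu(\{r\le d\le2r\})\,.
\]
The right-hand side tends to zero as $r\to0^+$.

\medskip

\noindent{\it Step three}: In normal coordinates on a small ball contained in $N\setminus\Gamma$, the energy $\FF$ is given by a Euclidean integrand which is close to the area. In these coordinates, \eqref{first variation} gives
\[
\dd(V_j,\rho)\le C\,\delta_{-\infty}(V_j)+C\rho\,\FF(V_j)\qquad\forall\rho\le1\,.
\]
Thus Theorem \ref{thm main} applies, and gives the remaining conclusions in $N\setminus\Gamma$. By step two, and since $\|T\|\le\mu$, they hold in $N$.
\end{proof}

Theorems \ref{thm sharp} and \ref{thm PS} contain the first three assertions of the theorem in the introduction. We now turn to the last one.

\subsection{Min-max values}
Let $K$ be a compact metric space and let $K_0\subset K$ be closed, possibly empty. A {\bf sweepout} is a continuous family $\{V_t\}_{t\in K}$ of integral $m$-varifolds in $N$, with supports in a common compact set.

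A {\bf deformation} of a sweepout is a family $\{(\exp X_t)_\#V_t\}_{t\in K}$, where $\exp X$ denotes the map $x\mapsto\exp_x(X(x))$, and
\[
X_t=\sum_{i=1}^\ell\chi_i(t)\,X^i\,,\qquad X^i\in C^\infty_c(N\setminus\Gamma;TN)\,,\quad\chi_i\in C(K)\,,\quad\chi_i=0\ \mbox{ on $K_0$}\,.
\]
We require that $\exp(sX_t)$ be a diffeomorphism for all $s\in[0,1]$ and $t\in K$. Any class of sweepouts which is closed under families of isotopies fixing $\Gamma$, trivial for $t\in K_0$, is closed under deformations.

\begin{theorem}[Min-max theorem]\label{thm minmax}
Let $\mathcal P$ be a nonempty class of sweepouts which is closed under deformations, and let
\[
w:=\inf_{\{V_t\}\in\mathcal P}\ \max_{t\in K}\FF(V_t)\,.
\]
Assume that $w>w_0:=\sup\{\FF(V_t):t\in K_0,\ \{V_t\}\in\mathcal P\}$, with $\sup\emptyset=-\infty$. Let $\{V^j_t\}\in\mathcal P$ be any sequence such that $\max_t\FF(V^j_t)\to w$. Then, up to extracting a subsequence, there are $t_j\in K$ such that $V^j_{t_j}\to V$, where $V$ is an integral varifold, $F$-stationary in $N\setminus\Gamma$, with $\FF(V)=w$.
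\end{theorem}

\begin{proof}
By Theorem \ref{thm PS}, it suffices to prove the following claim: if $0<\e<w-w_0$ and $j$ is large, then there is $t\in K$ with $\FF(V^j_t)\ge w-\e$ and $\delta_{-\infty}(V^j_t)\le\e$.

We use the analogue of \eqref{expansion}. There are $s_0\in(0,1)$ and $C_0$ such that, if $\|X\|\le1$ and $0\le s\le s_0$, then $\exp(sX)$ is a diffeomorphism, and
\begin{equation}\label{expansion 2}
\big|\FF(\exp(sX)_\#V)-\FF(V)-s\,\delta_FV(X)\big|\le C_0\,s^2\,\FF(V)
\end{equation}
for every compactly supported varifold $V$. In case (R), indeed, the differential of $\exp(sX)$ at $x$ is a smooth function of $s$, $x$, $X(x)$ and $\nabla X(x)$, which range in a compact set. So \eqref{expansion 2} follows from the area formula and Taylor's formula. We fix $s\in(0,s_0]$ with $C_0\,s\,(w+1)\le\e/2$.

Suppose that the claim fails for some $j$ such that $\max_t\FF(V^j_t)<w+\min\{1,s\e/2\}$. The compact set $K_1=\{t:\FF(V^j_t)\ge w-\e\}$ is disjoint from $K_0$. For each $t\in K_1$ there is $X\in C^\infty_c(N\setminus\Gamma;TN)$ with $\|X\|\le1$ and $\delta_FV^j_t(X)<-\e$. The same inequality holds, with the same $X$, for nearby values of $t$. By a partition of unity we obtain $X_t=\sum_i\chi_i(t)X^i$, vanishing for $t\in K_0$, such that
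\[
\|X_t\|\le1\,,\qquad\delta_FV^j_t(X_t)\le0\quad\mbox{on $K$}\,,\qquad\delta_FV^j_t(X_t)\le-\e\quad\mbox{on $K_1$}\,.
\]
The sweepout $V'_t=\exp(sX_t)_\#V^j_t$ belongs to $\mathcal P$. By \eqref{expansion 2},
\[
\FF(V'_t)\le\FF(V^j_t)-\frac{s\e}2<w\quad\mbox{on $K_1$}\,,\qquad\FF(V'_t)<w-\e+\frac{s\e}2<w\quad\mbox{on $K\setminus K_1$}\,.
\]
Since $K$ is compact, this contradicts the definition of $w$.
\end{proof}

\begin{remark}
When $K$ is a point and $K_0=\emptyset$, the theorem says that every minimizing sequence in an isotopy class of surfaces with boundary $\Gamma$ subconverges to a stationary integral varifold. In general, if the slices of the sweepouts are integral currents with boundary $\Gamma$, then $V=V_T+2W$ with $\partial T=\llbracket\Gamma\rrbracket$, by Theorem \ref{thm PS}. For the area, Allard's theorem shows that $V$ is smooth on a dense open subset of its support outside of $\Gamma$. In the Euclidean case, the recent preprint \cite{OAI}, which we do not use, bounds the dimension of the interior singular set by $m-1$.
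\end{remark}

For $F\equiv1$, the next result is the existence theorem of Almgren \cite{Alm65}.

\begin{corollary}\label{cor existence}
Let $N$ and $F$ be as in {\rm (R)}. Then $N$ contains a nonzero $F$-stationary integral $m$-varifold.
\end{corollary}

\begin{proof}
We may assume that $N$ is connected and oriented, since a stationary integral varifold in the orientation cover projects to one in $N$. Let $k=n-m$ and fix a smooth triangulation of $N$. Let $f:N\to\R^k$ be affine on each simplex, and such that the images of any $k+1$ vertices are affinely independent. Let $K\subset\R^k$ be a closed ball containing $f(N)$ in its interior, and let $K_0=\partial K$.

For $t\in K$, the fiber $f^{-1}(t)$ meets each $n$-simplex in its section by an affine $m$-plane, and meets each $(n-1)$-simplex in a set of dimension at most $m-1$. By dominated convergence, the fibers form a continuous family, both as integral varifolds and as integral cycles. They are empty for $t\in K_0$. Let $\mathcal P$ consist of the sweepouts obtained from this one by finitely many deformations. The associated families of cycles are all homotopic relative to $K_0$.

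We use two results of Almgren \cite{Alm62}. First, the $k$-th homotopy group of the space of integral $m$-cycles in $N$ is isomorphic to $H_n(N;\mathbb Z)$, and the family of the fibers of $f$ corresponds to a generator. Second, there is $\nu>0$ such that every $k$-parameter family of cycles with masses less than $\nu$, vanishing on $K_0$, is homotopically trivial. Since $F\ge1/2$, it follows that $w\ge\nu/2>0=w_0$. We conclude by Theorem \ref{thm minmax}, applied with $\Gamma=\emptyset$.
\end{proof}

\end{document}
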